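\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathbf{h}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\begin{frontmatter}
\title{Vanishing Viscosity Limit under the Energy Bound Alone, and Short Wave-Long Wave Interactions in Planar Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vanishing viscosity limit for the one dimensional isentropic Navier-Stokes equations holds under the energy bound alone. For every $\gamma>1$, a sequence of solutions with bounded initial energy has a subsequence converging almost everywhere to a finite-energy solution of the Euler equations. No bound on the gradient of the density is assumed or proved. Compactness persists for any viscous stress of the natural size and for forces whose gradient part is only bounded in $L^1$. As an application, we take the inviscid limit in planar magnetohydrodynamics coupled to a nonlinear Schr\"odinger equation through Benney's interaction. The interaction coefficient and the magnetic permeability stay fixed, so the limit system remains coupled. The proof replaces the Kanel'--Bresch--Desjardins estimate by time averages along particle paths.
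\end{abstract}
\end{frontmatter}

\section{Introduction}

In Benney's theory \cite{Be}, a long wave acts as the potential in the Schr\"odinger equation of a short wave, whose intensity acts back as a force. Dias and Frid \cite{DFr} took the long wave to be a viscous gas and posed the Schr\"odinger equation in its Lagrangian coordinate. Marroquin \cite{M} extended the model to planar magnetohydrodynamics (MHD), having auroras in mind. We consider it on $\Omega=(0,1)$ in the form
\begin{align}
&\rho_t+(\rho u)_x=0,\label{E1}\\
&(\rho u)_t+\Big(\rho u^2+p+\tfrac\beta2|\h|^2-\alpha|\psi(t,Y)|^2\Big)_x=(\e u_x+\Sigma)_x,\label{E2}\\
&(\rho\w)_t+(\rho u\w-\beta\h)_x=(\mu\w_x)_x,\label{E3}\\
&\beta\h_t+(\beta u\h-\beta\w)_x=(\nu\h_x)_x,\label{E4}\\
&i\psi_t+\psi_{yy}=|\psi|^2\psi+\alpha v\psi.\label{E5}
\end{align}
The unknowns are the density $\rho$, the velocity $(u,\w)\in\mathbb R\times\mathbb R^2$, the transverse magnetic field $\h\in\mathbb R^2$ and the wave function $\psi(t,y)$. The pressure is $p=a\rho^\gamma$, with $a>0$ and $\gamma>1$. The mass coordinate and the specific volume are given by
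\[
y=Y(t,x)=\int_0^x\rho(t,x')\,dx',\qquad v(t,Y(t,x))=1/\rho(t,x).
\]
The total mass is one, and $u,\w,\h,\psi$ vanish at the end points. The positive constants $\e,\mu$ are the viscosities, $\nu$ is the magnetic diffusivity, $\beta$ the permeability and $\alpha$ the interaction coefficient.

The interaction energy in \cite{M} has the form $\alpha g(v)f(|\psi|^2)$. We use Benney's bilinear choice $\alpha v|\psi|^2$. The term $\Sigma$ is an additional small stress. It leaves room for the thermal part of the pressure, which in \cite{M} is multiplied by a vanishing parameter.

The question is what happens as $\e\to0$. In \cite{DFr} and \cite{M} the interaction is switched off together with the viscosity. In \cite{M} one needs $\alpha=o(\e^{1/2})$ and $\beta=o(\e)$, so that in the limit the magnetic field is zero and the two waves exert no force on each other. For related couplings with other conservation laws see \cite{DFF}, and for the multidimensional model see \cite{FMP}.

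Both works rest on the theorem of Chen and Perepelitsa \cite{CP} on the inviscid limit of the isentropic Navier-Stokes equations. Its central ingredient is the estimate
\begin{equation}\label{BD}
\e^2\int\frac{\rho_x^2}{\rho^3}\,dx+\e\iint\rho^{\gamma-3}\rho_x^2\,dx\,dt\le C,
\end{equation}
which goes back to Kanel' \cite{Ka} and is a case of the Bresch--Desjardins entropy \cite{BD}. Estimates of this type also underlie the extensions to density-dependent viscosities \cite{HPW}, other pressure laws \cite{SS} and nonlocal forces \cite{CCYZ}. For small $BV$ solutions a different approach is given in \cite{CKV}.

Estimate \eqref{BD} has three costs. It must be imposed on the initial data, which therefore have to be smoothed and lifted from the vacuum at a rate tied to $\e$. It requires the viscosity to be a function of the density alone. And it is not adapted to forces which, like the Lorentz force, do not vanish with the density.

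We show that \eqref{BD} is not needed: the energy and its dissipation already imply compactness. The idea is as follows. Let $S$ be the viscous stress, and average $p-S$ in time along each particle path. By the momentum equation, the $y$-derivative of this average is, up to the force, a difference quotient of $u$ in time. It is therefore regular in $y$ however rough the density may be. If the pressure is of size $P$ and the averaging time is $\e/P$, the dissipation keeps the average close to $p$. We split each entropy according to the dyadic size of the pressure, and compare each piece with its value at the corresponding average. No averaging across particles takes place, so nearby vacuum does no harm.

Time integrals of the stress along particle paths were used by Kazhikhov and Shelukhin \cite{KS}, at fixed viscosity. The comparison is in the spirit of the commutator estimate of \cite{CET}. Our higher integrability estimate is an interaction identity of div-curl type, as in \cite{GP}. The final reduction of the Young measure is taken from \cite{CP}.

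The results are stated in Section \ref{results}. Section \ref{viscous} deals with the viscous solutions and Section \ref{limit} with the limit equations. The new estimates are in Section \ref{estimates}, and we pass to the limit in Section \ref{process}.

\section{Main results}\label{results}

Fix $T>0$ and let $Q=(0,T)\times\Omega$. We first consider a gas subject to unspecified stresses $S$ and $\Pi$:
\begin{equation}\label{G}
\begin{gathered}
\rho_t+(\rho u)_x=0,\qquad(\rho u)_t+(\rho u^2+p+\Pi)_x=S_x,\\
u|_{\partial\Omega}=0,\qquad\int_\Omega\rho\,dx=1.
\end{gathered}
\end{equation}
A solution is called \emph{strong} if $\rho\in L^\infty(0,T;H^1)$ is continuous and positive on $\overline Q$, $u\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$, and $S,\Pi\in L^2(0,T;H^1)$. This regularity only serves to justify the computations. None of these norms enters the estimates.

\begin{theorem}\label{thm1}
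Let $\gamma>1$, and let $(\rho^\e,u^\e,S^\e,\Pi^\e)$, $\e\to0$, be a sequence of strong solutions of \eqref{G} such that
\begin{multline}\label{H}
\sup_t\int_\Omega\big(\rho^\e|u^\e|^2+(\rho^\e)^\gamma\big)dx+\iint_Q\Big(\e|u^\e_x|^2+\frac{|S^\e|^2}{\e}+|\Pi^\e_x|\Big)dx\,dt\\
+\int_0^T\|\Pi^\e\|_{L^\infty(\Omega)}^2\,dt\le C_0.
\end{multline}
Then the following hold along a subsequence.
\begin{itemize}
\item[(i)] $(\rho^\e,\rho^\e u^\e)\to(\rho,\rho u)$ a.e., in $L^1(Q)$, and weakly in $L^1(\Omega)$ uniformly in $t\in[0,T]$. Moreover $\rho^\e\to\rho$ in $L^{\gamma+1}(I\times\Omega)$ for every $I\Subset(0,T)$. The limit satisfies the continuity equation, with no flux through $\partial\Omega$.
\item[(ii)] For every weak entropy pair with generator in $C_c^\infty(\mathbb R)$, the entropy dissipation of $(\rho,u)$ is a Radon measure in $Q$.
\item[(iii)] Suppose that the force is equi-integrable with respect to mass:
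\begin{equation}\label{EI}
\lim_{L\to\infty}\limsup_{\e\to0}\iint_Q\big(|\Pi^\e_x|-L\rho^\e\big)_+\,dx\,dt=0.
\end{equation}
Then $(\rho u)_t+(\rho u^2+p+\Pi^*)_x=0$ in $\mathcal D'(Q)$, where $\Pi^*$ is the weak limit of $\Pi^\e$.
\end{itemize}
\end{theorem}

When $\Pi=0$ and $S$ is a viscous stress, \eqref{H} is just the energy estimate.

\begin{corollary}\label{cor}
Let $(\rho^\e,u^\e)$ be strong solutions of the Navier-Stokes equations, that is, of \eqref{G} with $\Pi^\e=0$ and $S^\e=\e k^\e u_x^\e$. Here $k^\e(t,x)$ is any coefficient between two fixed positive constants. Suppose that the initial energies $E_0^\e$ are bounded and that $(\rho^\e_0,\rho_0^\e u_0^\e)\to(\rho_0,\rho_0u_0)$ in the sense of distributions. Then a subsequence converges as in Theorem \ref{thm1} to a weak solution of the isentropic Euler equations with data $(\rho_0,\rho_0u_0)$, and
\[
\int_\Omega\Big(\frac{\rho u^2}2+\frac p{\gamma-1}\Big)(t)\,dx\le\limsup_{\e\to0}E_0^\e\qquad\text{for a.e. }t.
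\]
\end{corollary}

The data may thus oscillate, or approach the vacuum, at any rate. The corollary extends to weak solutions which, for fixed $\e$, are $L^1$ limits of strong solutions with uniformly bounded energy: one applies it to a strong solution at distance less than $\e$.

We return to \eqref{E1}--\eqref{E5}. In a strong solution of this system we also require that $\w,\h$ be as regular as $u$, that $\psi\in L^\infty(0,T;H^2\cap H_0^1)$, and that $\Sigma\in L^2(0,T;H^1)$. The energy is
\begin{multline*}
\mathcal E=\int_\Omega\Big(\frac\rho2(u^2+|\w|^2)+\frac p{\gamma-1}+\frac\beta2|\h|^2+\alpha|\psi(t,Y)|^2\Big)dx\\
+\int_0^1\Big(|\psi_y|^2+\frac12|\psi|^4\Big)dy .
\end{multline*}

\begin{theorem}\label{thm2}
Fix $\gamma>1$ and $\alpha,\beta,\nu>0$. Let $\e\to0$, $\mu=\mu_\e\to\mu_0\in[0,\infty)$ and $\|\Sigma^\e\|_{L^2(Q)}=o(\e^{1/2})$. Let $(\rho^\e,u^\e,\w^\e,\h^\e,\psi^\e)$ be strong solutions of \eqref{E1}--\eqref{E5}. Suppose that $\mathcal E^\e(0)$ is bounded and that the initial values of $(\rho^\e,\rho^\e u^\e,\rho^\e\w^\e,\h^\e,\psi^\e)$ converge in the sense of distributions. Then, along a subsequence,
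\begin{itemize}
\item $(\rho^\e,\rho^\e u^\e)$ converges as in Theorem \ref{thm1}(i), (ii), and $\rho^\e\w^\e\rightharpoonup\rho\w$ in $L^1(Q)$;
\item $\h^\e\rightharpoonup\h$ in $L^2(0,T;H_0^1)$ and $\sqrt{\rho^\e}\,\h^\e\to\sqrt\rho\,\h$ in $L^2(Q)$;
\item $Y^\e\to Y$ and $\psi^\e\to\psi$ uniformly.
\end{itemize}
The limit is a weak solution of the coupled system with $\e=0$, $\Sigma=0$ and $\mu=\mu_0$, in the sense of Definition \ref{def}. For a.e. $t$,
\begin{equation}\label{enineq}
\mathcal E(t)+\int_0^t\!\int_\Omega(\mu_0|\w_x|^2+\nu|\h_x|^2)\,dx\,ds\le\limsup_{\e\to0}\mathcal E^\e(0).
\end{equation}
If $\h^\e\equiv0$, or if $\rho>0$ a.e., the momentum equation \eqref{E2} with zero right hand side also holds in $\mathcal D'(Q)$.
\end{theorem}

Viscous solutions exist for all regular data, by Proposition \ref{exist}. Any datum of finite energy can be approximated by regular ones with convergent energies. Hence the coupled inviscid system has a solution on $(0,T)$ for every such datum. Taking $\w=\h=0$, this includes the Euler--Schr\"odinger system, with the fluid equations in their usual weak form and vacuum allowed.

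Some things are not proved here. We do not keep a thermal pressure of fixed size, nor a fixed interaction which is nonlinear in $v$. Theorem \ref{thm1} covers such terms when they are $O(\e^{1/2})$ in $L^2$. We obtain the global energy inequality and finite entropy dissipation, but not a local energy inequality. Finally, no uniqueness of the limit is claimed.

\section{Viscous solutions}\label{viscous}

\subsection{Lagrangian coordinates}

Let $(\rho,u,S,\Pi)$ be a strong solution of \eqref{G} satisfying \eqref{H}, with $\e\le1$. Extend it to $\mathbb T=\mathbb R/2\mathbb Z$, with $u$ odd and $\rho,S,\Pi$ even. It remains a strong solution. The map $(t,x)\mapsto(t,Y(t,x))$ is bi-Lipschitz, and we denote its inverse by $(t,X(t,y))$. We keep the same letters for functions of $(t,y)$. Then $dx=v\,dy$ and
\begin{equation}\label{L}
v_t=u_y,\qquad u_t+(p-S)_y=F,\qquad F:=-\Pi_y.
\end{equation}
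In terms of
\[
d:=\frac{\e u_y^2}{v}+\frac{vS^2}{\e},
\]
the bound \eqref{H} reads
\begin{equation}\label{HL}
\sup_t\int_{\mathbb T}(v+u^2+pv)\,dy+\iint(d+|F|)\,dy\,dt+\int_0^T\|\Pi\|_\infty^2\,dt\lesssim1.
\end{equation}
The constants in $\lesssim$ depend on $a,\gamma,T,C_0$, and later on a compact time interval, but never on $\e$.

\begin{lemma}\label{pot}
There is a function $\PP$ on $[0,T]\times\mathbb T$ with $\PP_y=u$, $\PP_t=S-p-\Pi$ and $|\PP|\lesssim1$. Moreover,
\begin{equation}\label{pL1}
\iint p\,dy\,dt=a\iint\rho^{\gamma+1}dx\,dt\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
The potential exists by \eqref{L}, and it is periodic because $u$ is odd. Normalize it by $\int v\PP\,dy=0$ at $t=0$. The right hand side of
\[
\frac d{dt}\int v\PP\,dy=\int\big(v(S-p-\Pi)-u^2\big)\,dy
\]
is bounded in $L^1(0,T)$, and the oscillation of $\PP(t,\cdot)$ is at most $\int|u|\,dy$. Thus $\PP$ is bounded. Now integrate $p=S-\Pi-\PP_t$. Since $\rho\lesssim1+p$, we have $\iint|S|\lesssim\e^{1/2}(1+\iint p)^{1/2}$, and \eqref{pL1} follows.
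\end{proof}

\subsection{A priori estimates and existence}

In the mass coordinate, \eqref{E1}--\eqref{E4} consist of \eqref{L} with
\begin{equation}\label{SPi}
S=\e u_x+\Sigma,\qquad\Pi=\tfrac\beta2|\h|^2-\alpha|\psi|^2,
\end{equation}
together with
\begin{equation}\label{Lwh}
\w_t=(\beta\h+\mu\w_x)_y,\qquad\beta(v\h)_t=(\beta\w+\nu\h_x)_y .
\end{equation}
Multiply the equations for $u,\w,\h$ by these functions, and \eqref{E5} by $\overline\psi_t$. This gives
\begin{equation}\label{energy}
\frac{d\mathcal E}{dt}+\int_\Omega(\e u_x^2+\mu|\w_x|^2+\nu|\h_x|^2)\,dx=-\int_\Omega\Sigma u_x\,dx.
\end{equation}
Under the hypotheses of Theorem \ref{thm2}, the energy and the dissipation are therefore uniformly bounded. In particular $\psi$ is bounded in $L^\infty(0,T;H_0^1)$. Since $\|\h\|_\infty^2\le2\|\h\|_2\|\h_x\|_2$, the field $\h$ is bounded in $L^4(0,T;L^\infty)$. Hence \eqref{H} holds for \eqref{SPi}.

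\begin{proposition}\label{exist}
Let $\Sigma=0$. Let $\rho_0\in W^{1,\infty}(\Omega)$ be positive on $\overline\Omega$ with mass one, $u_0,\w_0,\h_0\in H_0^1$ and $\psi_0\in H^2\cap H_0^1$. Then \eqref{E1}--\eqref{E5} has a strong solution on $[0,T]$ with these data.
\end{proposition}

\begin{proof}
By \cite[Theorem 2.1]{M}, applied with zero thermal pressure, a strong solution exists when the interaction energy is $\alpha g(v)f(|\psi|^2)$. There $g,f\ge0$ are smooth and vanish at $0$, and $g'$, $f'$ have compact support in $(0,\infty)$ and $[0,\infty)$ respectively. Choose $g(v)=v$ on $[1/N,N]$ and $f(s)=s$ on $[0,N]$.

As long as $1/N\le v\le N$ and $|\psi|^2\le N$, this solution solves our system. During that time $\psi$, $\PP$ and $\int\|\Pi\|_\infty dt$ are bounded independently of $N$. Since $S=\e(\log v)_t$,
\[
\e\log v(t,y)=\e\log v_0(y)+\PP(t,y)-\PP(0,y)+\int_0^t(p+\Pi)\,ds.
\]
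As in \cite{KS}, this bounds $v$ from below. Then $p$ is bounded, and the same formula bounds $v$ from above. For large $N$ the constraints are therefore never reached.
\end{proof}

\section{Limit equations}\label{limit}

\subsection{Isentropic Euler equations}

Set
\[
\vartheta=\frac{\gamma-1}2,\qquad z=\frac{\sqrt{a\gamma}}{\vartheta}\rho^\vartheta,\qquad\lambda=\frac{3-\gamma}{2(\gamma-1)}.
\]
Then $pv=\vartheta^2z^2/\gamma$, and $z$ is a multiple of $p^{\vartheta/\gamma}$. Let $\pi$ be the probability measure on $(-1,1)$ with density proportional to $(1-s^2)^\lambda$. For a \emph{generator} $\zeta:\mathbb R\to\mathbb R$ put
\begin{equation}\label{pair}
\eta=\int\zeta(u+zs)\,d\pi(s),\qquad q=\vartheta\rho z\int s\,\zeta(u+zs)\,d\pi(s).
\end{equation}
The weak entropy pairs of the Euler equations are $(\rho\eta,\rho u\eta+q)$; see \cite{LPT,CP}. We regard $\eta$ and $q$ as functions of $(p,u)$. The entropy conditions are then $q_p=\eta_u$ and $q_u=-\eta_v$. Hence solutions of \eqref{L} satisfy
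\begin{equation}\label{balance}
\eta_t+q_y=\eta_u(S_y+F).
\end{equation}
We shall also use the primitive $E(p,u)=\int_0^p\eta(p',u)\,dp'$, for which $E_p=\eta$ and $E_u=q$.

Three exponents are fixed throughout:
\[
\kappa=\min\{1,\lambda+1\},\qquad b=\max\{1/2,1/\gamma\},\qquad r\in(1-\kappa,1-b).
\]
Note that $b<\kappa$ for every $\gamma>1$. For intervals $J$ and shifts $l$, the density of $\pi$ satisfies
\begin{equation}\label{pi}
\pi(J)\lesssim|J|^\kappa,\qquad\|\pi(\cdot+l)-\pi\|_{L^1}\lesssim|l|^\kappa .
\end{equation}

We need two known results. The first is a special case of the div-curl lemma of \cite{CDM}.

\begin{proposition}\label{divcurl}
Let two sequences of vector fields on a rectangle converge weakly in $L^s$ for some $s>2$. If their divergences are precompact in the dual of $W_0^{1,\infty}$, then their determinant converges weakly in $L^1$ to the determinant of the limits.
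\end{proposition}

The second is the reduction theorem of \cite[Sections 5--7]{CP}, which builds on \cite{DP,DCL,LPT,LPS,LW}. Let $\mathfrak n$ be a nonnegative measure of mass at most one on $\mathbb H=\{(\rho,u):\rho>0\}$. The missing mass is assigned to the vacuum, where all weak entropy pairs vanish. Write $\overline f=\int_{\mathbb H}f\,d\mathfrak n$.

\begin{proposition}\label{reduction}
Suppose that $\overline{\rho^{\gamma+1}+\rho|u|^3}<\infty$ and that
\begin{equation}\label{tartar}
\overline{\rho(\eta_1q_2-\eta_2q_1)}=\overline{\rho\eta_1}\;\,\overline{\rho u\eta_2+q_2}-\overline{\rho\eta_2}\;\,\overline{\rho u\eta_1+q_1}
\end{equation}
for all generators $\zeta_1,\zeta_2\in C_c^\infty(\mathbb R)$. Then $\mathfrak n$ is zero or a unit point mass.
\end{proposition}

\subsection{The coupled system}

In the presence of vacuum, $Y(t,\cdot)$ is continuous and nondecreasing but not invertible. Following \cite{Wa}, we interpret the specific volume as the measure $V(t)=Y(t,\cdot)_\#dx$. For a function $\chi(t,y)$ we write $\chi^\circ(t,x)=\chi(t,Y(t,x))$.

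\begin{definition}\label{def}
Let $(\rho,u,\w,\h,\psi)$ have bounded energy, with $\rho\in L^{\gamma+1}(Q)$, $\h\in L^2(0,T;H_0^1)$, $\psi\in L^\infty(0,T;H^1_0)$ and, if $\mu_0>0$, $\w\in L^2(0,T;H_0^1)$. It is a \emph{weak solution} if the following hold.
\begin{itemize}
\item The continuity equation holds with initial value $\rho_0$ and no flux through $\partial\Omega$.
\item $i\psi_t+\psi_{yy}=|\psi|^2\psi+\alpha V\psi$ in the sense of distributions, and $\psi(0)=\psi_0$.
\item For all $\chi\in C_c^\infty([0,T)\times(0,1))$, with $\Pi=\frac\beta2|\h|^2-\alpha|\psi^\circ|^2$,
\begin{align}
&\iint_Q\rho\big(u(\chi_t)^\circ+(p+\Pi)(\chi_y)^\circ\big)+\int_\Omega\rho_0u_0\,\chi^\circ|_{t=0}=0,\label{W1}\\
&\iint_Q\rho\big(\w(\chi_t)^\circ-(\beta\h+\mu_0\w_x)(\chi_y)^\circ\big)+\int_\Omega\rho_0\w_0\,\chi^\circ|_{t=0}=0,\label{W2}\\
&\iint_Q\big(\beta\h(\chi_t)^\circ-\rho(\beta\w+\nu\h_x)(\chi_y)^\circ\big)+\beta\int_\Omega\h_0\,\chi^\circ|_{t=0}=0.\label{W3}
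\end{align}
\end{itemize}
\end{definition}

These are the weak forms of \eqref{L} and \eqref{Lwh}. For smooth solutions without vacuum they are equivalent to \eqref{E2}--\eqref{E4} with $\e=0$, $\Sigma=0$, $\mu=\mu_0$. The test functions are constant across a vacuum interval, so no form of Ohm's law is imposed inside it.

\section{Uniform estimates}\label{estimates}

In this section we use only \eqref{L} and \eqref{HL}, and integrals are taken with respect to $dy\,dt$. Test functions $\chi\in H^1\cap L^\infty$ vanish for $t$ outside a fixed interval $I\Subset(0,T)$. We measure them by $\|\chi\|_\infty$ and by
\[
\nn\chi=\big\|(1+p)^{-1/2}\chi_t\big\|_{L^2}+\big\|v^{-1/2}(1+|u|)^{-1/\gamma}\chi_y\big\|_{L^2}.
\]
Split $F=F_1+F_2$ so that $|F_1|\le\e^{-1/4}$ and
\[
\|F_2\|_{L^1}=\F:=\iint(|F|-\e^{-1/4})_+\lesssim1 .
\]
Our goal is the following estimate, in which $c=\min\{1/4,\vartheta/\gamma\}$.

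\begin{proposition}\label{main}
Let $\zeta$ be smooth and supported in $[-1,1]$, with $\|\zeta\|_{C^4}\le1$. Let $R\ge1$, and let $\eta$ be generated by $\zeta_R(\xi)=\zeta(\xi/R)$. For small $\e$, uniformly in $R$,
\begin{equation}\label{mainest}
\Big|\iint\chi\,\eta_uS_y\Big|\lesssim\Big(\frac1{R^2}+\frac\F R\Big)\|\chi\|_\infty+\e^cR^{b-1}\nn\chi .
\end{equation}
\end{proposition}

\subsection{Averages along particle paths}

Fix a pressure level $P\ge\e^{1/2}$. Let $v_P,z_P$ be the values of $v,z$ at $p=P$, so that $Pv_P\approx z_P^2$. Set
\[
\tau=\frac\e P\le\e^{1/2},\qquad J_t=[t-2\tau,t+2\tau],\qquad D(t,y)=\frac1\tau\int_{J_t}d(s,y)\,ds .
\]
Time integrals below are over compact subintervals of $(0,T)$, and $\e$ is so small that all the windows $J_t$ lie in $(0,T)$. Thus $\iint D\lesssim1$. For $\sigma\in[\tau,2\tau]$ define
\[
u^\sigma(t)=u(t+\sigma),\qquad\tilde p_\sigma(t)=\frac1\sigma\int_t^{t+\sigma}(p-S)\,ds,\qquad\tilde F_\sigma(t)=\frac1\sigma\int_t^{t+\sigma}F\,ds,
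\]
with $y$ fixed. By \eqref{L},
\begin{equation}\label{avg}
\frac{u^\sigma-u}\sigma+\partial_y\tilde p_\sigma=\tilde F_\sigma .
\end{equation}
We write $[\,\cdot\,]$ for truncation to the interval $[-8P,8P]$.

\begin{lemma}\label{point}
Let each of $p_1,p_2$ be either a value $p(s,y)$ with $s\in J_t$, or the average of $(p-S)(\cdot,y)$ over a subinterval of $J_t$ of length at least $\tau$. Then
\[
\big|[p_1]-[p_2]\big|\lesssim\Big(\frac{\e D(t,y)}{v(t,y)+v_P}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $v^*=\max_{J_t}v$, let $p^*$ be the corresponding pressure, and put $\ell=(\e D/v^*)^{1/2}$. We first show that the left hand side is $\lesssim\ell$. This is clear unless $\ell\le c_1P$, with $c_1$ a small constant.

In that case we use $|(\sqrt v)_t|\le\frac12(d/\e)^{1/2}$. The oscillation of $\sqrt v$ on $J_t$ is at most $\sqrt{v^*}\,\ell/P$. Hence $p=p^*(1+O(\ell/P))$ on $J_t$, and the averages of $|S|$ are $O(\ell)$. So $p_i=p^*+O(\ell(1+p^*/P))$. If $p^*\le16P$ this gives the claim. Otherwise $p_1,p_2>8P$ and the left hand side vanishes.

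If $p^*\le16P$ then $v^*\gtrsim v_P$, and the lemma is proved. If $p^*>16P$, the left hand side vanishes unless $\int|S|\ge\frac12\int p$ on a subinterval of length at least $\tau$. Then $\int S^2/p\ge\frac14\int p\ge4P\tau$. Since $pv\ge Pv_P$ there, we have $S^2/p\le\e d/(Pv_P)$. Therefore $\e D/v_P\ge4P^2$, which suffices.
\end{proof}

The next lemma takes the place of \eqref{BD}. It controls time increments of the velocity instead of space derivatives of the density.

\begin{lemma}\label{incr}
Let $W(p,u)\ge0$ be continuous and compactly supported in $\{|p|\le8P\}$. For $\sigma\in[\tau,2\tau]$,
\[
\frac1\sigma\iint(u^\sigma-u)\int_u^{u^\sigma}W(\tilde p_\sigma,\xi)\,d\xi\;\lesssim\;\sup W+\F\,\sup_p\int W(p,\xi)\,d\xi .
\]
\end{lemma}

\begin{proof}
Write $\tilde p=\tilde p_\sigma$, and let
\[
B(p,u)=\int_0^p\!\int_0^uW,\qquad H=\int_u^{u^\sigma}W(\tilde p,\xi)\,d\xi=B_p(\tilde p,u^\sigma)-B_p(\tilde p,u).
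\]
Multiply \eqref{avg} by $\theta(t)H$, where $\theta\ge0$ is a smooth cut-off. We have
\[
-H\tilde p_y=-\partial_y\big(B(\tilde p,u^\sigma)-B(\tilde p,u)\big)+B_u(\tilde p,u^\sigma)u_y^\sigma-B_u(\tilde p,u)u_y .
\]
Integrate, and shift time by $\sigma$ in the middle term. This gives
\[
-\iint\theta H\tilde p_y=\iint u_y\Big(\theta(t-\sigma)B_u\big(\tilde p(t-\sigma),u\big)-\theta(t)B_u\big(\tilde p(t),u\big)\Big).
\]
As a function of $p$, $B_u$ depends only on $[p]$, has Lipschitz constant $\sup W$, and is bounded by $8P\sup W$. We use Lemma \ref{point}, $|u_y|\le(vd/\e)^{1/2}$ and $\sigma P\le2\e$. The last integral is then
\[
\lesssim\sup W\iint\big((dD)^{1/2}+(\e vd)^{1/2}\big)\lesssim\sup W .
\]

The contribution of $F_2$ is $\lesssim\F\sup|H|$. For $F_1$, note that $H^2\le(\sup W)(u^\sigma-u)H$. Hence
\[
\e^{-1/4}|H|\le\frac{(u^\sigma-u)H}{2\sigma}+\frac{\sigma\e^{-1/2}}2\sup W .
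\]
The first term is absorbed, and $\sigma\e^{-1/2}\le2$.
\end{proof}

\subsection{Entropy dissipation at one pressure level}

Let $\Lambda\ge1$, and let $G(p,u)$ be smooth on $\mathbb R^2$ and supported in $K\times[-\Lambda,\Lambda]$. We allow two cases:
\[
K=[P/2,2P],\ \ N=[P/4,4P];\qquad\text{or}\qquad K=[-2P,2P],\ \ N=(0,4P].
\]
Put $\Phi=G_p$, $\Psi=G_u$, $\varphi=G_{pu}$, and
\begin{gather*}
A_1=\sup\Big(|\varphi_u|+\frac P{z_P}|\varphi_p|\Big),\qquad A_2=\sup_p\int|\varphi_u|\,du,\\
A_3=\frac P{z_P^2}\sup|\Phi_p|,\qquad\mathcal D(N)=\iint d\,\one_{\{p\in N\}}.
\end{gather*}
Observe that $|\varphi|\le A_2$, $|\varphi|\lesssim A_1z_P$ and $|\Phi|\lesssim A_3z_P^2$.

\begin{lemma}\label{level}
We have
\begin{multline*}
\Big|\iint\chi\,\varphi(p,u)S_y\Big|\lesssim\big(A_1(1+\Lambda\F)^{1/2}+A_2\F+A_3\mathcal D(N)\big)\|\chi\|_\infty\\
+\e^{1/4}\big(A_2\Lambda^b+A_3z_P\big)\nn\chi .
\end{multline*}
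\end{lemma}

\begin{proof}
We write $\tilde p=\tilde p_\tau$ and $\tilde F=\tilde F_\tau$, and let $\hat u$ be $u$ truncated to $[-\Lambda,\Lambda]$.

\emph{Step 1: regular and active points.} Define $e,e_N\ge0$ by
\[
e^2=z_P^{-2}\int_{J_t}d\,ds,\qquad e_N^2=z_P^{-2}\int_{J_t}d\,\one_{\{p\in N\}}\,ds .
\]
Then
\begin{equation}\label{ee}
e_N\le e,\qquad\iint e^2\lesssim\frac\tau{z_P^2},\qquad\iint e_N^2\lesssim\frac{\tau\mathcal D(N)}{z_P^2}.
\end{equation}
The right hand side in Lemma \ref{point} is $\lesssim Pe$. Since $|p_t|=\gamma p|u_y|/v$, we also have
\begin{equation}\label{pt}
|p_t|\lesssim\frac P{z_P}\Big(\frac d\tau\Big)^{1/2}\qquad\text{wherever }p\le4P .
\end{equation}

Call $(t,y)$ \emph{regular} if $p(\cdot,y)\le4P$ on $J_t$ and $\int_{J_t}|S|\,ds\le P\tau$. Call it \emph{active} if $p(s,y)\in K$ for some $s\in[t,t+\tau]$. We claim that
\begin{equation}\label{irr}
e_N\gtrsim1\qquad\text{at irregular active points}.
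\end{equation}
If $p$ leaves $N$ during $J_t$, it first moves by at least $P/4$ inside $N$. This motion is $\lesssim Pe_N$ by \eqref{pt}. If $p$ stays in $N$, then $v\gtrsim v_P$ on $J_t$, and irregularity gives $P\tau<\int_{J_t}|S|\,ds\lesssim P\tau e_N$. This proves the claim.

Next apply Lemma \ref{incr} with a bump $W$ equal to $1$ on $[-6P,6P]\times[-\Lambda,\Lambda]$. For $\sigma\in[\tau,2\tau]$ we get
\begin{equation}\label{du1}
\iint_{\{|\tilde p_\sigma|\le6P\}}|\hat u^\sigma-\hat u|^2\lesssim\tau(1+\Lambda\F).
\end{equation}
If $(t,y)$ is regular, then $|\tilde p_\sigma(t-\tau,y)|\le5P$ for all such $\sigma$. Comparing both terms with $\hat u(t-\tau)$, we obtain
\begin{equation}\label{du2}
\iint_{\rm regular}|\hat u(t+\tau)-\hat u(t+l)|^2\lesssim\tau(1+\Lambda\F),\qquad0\le l\le\tau .
\end{equation}
Let $o^2=\tau^{-1}\int_t^{t+\tau}|\hat u(t+\tau)-\hat u(s)|^2ds$ at regular points, and $o=0$ elsewhere. Then $\iint o^2\lesssim\tau(1+\Lambda\F)$.

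\emph{Step 2: comparison with the average.} Equations \eqref{L} and \eqref{avg} give
\begin{align*}
\varphi(p,u)S_y&=\varphi(p,u)u_t+\partial_y\Psi(p,u)-\Psi_u(p,u)u_y-\varphi(p,u)F,\\
0&=\varphi(\tilde p,u)\frac{u^\tau-u}\tau+\partial_y\Psi(\tilde p,u)-\Psi_u(\tilde p,u)u_y-\varphi(\tilde p,u)\tilde F .
\end{align*}
Subtracting, we find $\iint\chi\varphi S_y=I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=\frac1\tau\iint\Big(\int_t^{t+\tau}\chi\varphi(p,u)u_t\,ds-\chi\varphi(\tilde p,u)(u^\tau-u)\Big),\\
I_2&=-\iint\chi_y\big(\Psi(p,u)-\Psi(\tilde p,u)\big),\\
I_3&=-\iint\chi\big(\Psi_u(p,u)-\Psi_u(\tilde p,u)\big)u_y,\\
I_4&=\frac1\tau\iint\int_t^{t+\tau}F(s)\Big((\chi\varphi(\tilde p,u))(t)-(\chi\varphi(p,u))(s)\Big)ds .
\end{align*}
Since $\Psi_p=\varphi$, Lemma \ref{point} yields
\begin{gather*}
|I_2|\lesssim A_2\iint|\chi_y|\Big(\frac{\e D}v\Big)^{1/2}\one_{\{|u|\le\Lambda\}}\lesssim\e^{1/2}A_2\Lambda^{1/\gamma}\nn\chi,\\
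|I_3|\lesssim A_1\|\chi\|_\infty\iint(dD)^{1/2}\lesssim A_1\|\chi\|_\infty .
\end{gather*}

\emph{Step 3: the force.} The part $F_2$ contributes at most $2A_2\F\|\chi\|_\infty$ to $I_4$. For $F_1$, we use that for $s\in[t,t+\tau]$
\[
|\varphi(\tilde p,u)(t)-\varphi(p,u)(s)|\lesssim A_1\big(z_Pe+\one_{\rm regular}|\hat u(s)-\hat u(t)|\big).
\]
At regular points this follows from Lemma \ref{point}. The same is true at inactive points, where $\varphi(p(s),\cdot)=0$. At the remaining points it follows from \eqref{irr}.

By \eqref{ee} and \eqref{du2}, the right hand side has $L^1$ norm $\lesssim A_1\tau^{1/2}(1+\Lambda\F)^{1/2}$, and $\e^{-1/4}\tau^{1/2}\le1$. The increment of $\chi$ contributes at most $A_2\e^{-1/4}\tau\|\chi_t\|_{L^1}$. By \eqref{pL1} this is $\lesssim\e^{1/4}A_2\nn\chi$.

\emph{Step 4: the term $I_1$.} Its integrand is $K_1+K_2+K_3$, with
\begin{align*}
K_1&=\int_t^{t+\tau}\chi\varphi(p,u)u_t\,ds-\chi\int_u^{u^\tau}\varphi(p,\xi)\,d\xi,\\
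K_2&=\chi\int_u^{u^\tau}\big(\varphi(p,\xi)-\varphi(\tilde p,\xi)\big)d\xi,\qquad
K_3=\chi\int_u^{u^\tau}\big(\varphi(\tilde p,\xi)-\varphi(\tilde p,u)\big)d\xi .
\end{align*}
Lemma \ref{incr} with $W=|\varphi_u|$ gives $\tau^{-1}\iint|K_3|\lesssim(A_1+A_2\F)\|\chi\|_\infty$.

If $|\tilde p|\le6P$, Lemma \ref{point} gives $|K_2|\lesssim\|\chi\|_\infty A_1z_Pe\,|\hat u^\tau-\hat u|$. Otherwise the point is irregular and $\varphi(\tilde p,\cdot)=0$. Then $K_2$ vanishes unless the point is active, in which case $|K_2|\lesssim\|\chi\|_\infty A_3z_P^2e_N^2$ by \eqref{irr}. By \eqref{ee} and \eqref{du1},
\[
\frac1\tau\iint|K_2|\lesssim\big(A_1(1+\Lambda\F)^{1/2}+A_3\mathcal D(N)\big)\|\chi\|_\infty .
\]

To estimate $K_1$, let $\varkappa^2=\tau^{-1}\int_t^{t+\tau}|\chi_t|^2\one_{\{p\le4P\}}\,ds$, so that $\iint\varkappa^2\lesssim(1+P)\nn\chi^2$. We claim that
\begin{equation}\label{K1}
|K_1|\lesssim\|\chi\|_\infty\big(A_1z_Pe\,o+A_3z_P^2e_N^2\big)+\tau\varkappa\big(A_2o+A_3z_P^2e\big).
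\end{equation}
At inactive points $K_1=0$. At irregular active points write $\varphi u_t=\partial_t\Phi-\Phi_pp_t$ and integrate by parts in time. By \eqref{pt},
\[
|K_1|\lesssim A_3z_P^2\big(\|\chi\|_\infty(1+e_N)+\tau\varkappa\big),
\]
and \eqref{K1} follows from \eqref{irr}.

At a regular point set $\Gamma(s)=\int_s^{t+\tau}\varphi(p,u)u_t\,ds'$, and regard $u^\tau=u(t+\tau)$ as a constant. Differentiating $\Phi(p(s),u^\tau)-\Phi(p(s),u(s))$ shows that
\[
\Gamma(s)=\int_{u(s)}^{u^\tau}\varphi(p(s),\xi)\,d\xi+\int_s^{t+\tau}\big(\Phi_p(p,u^\tau)-\Phi_p(p,u)\big)p_t\,ds' .
\]
Therefore
\[
K_1=\chi(t)\int_t^{t+\tau}\big(\Phi_p(p,u^\tau)-\Phi_p(p,u)\big)p_t\,ds+\int_t^{t+\tau}\Gamma\chi_t\,ds .
\]
By \eqref{pt}, the first term is $\lesssim\|\chi\|_\infty A_1z_Pe\,o$, and $|\Gamma(s)|\lesssim A_2|\hat u^\tau-\hat u(s)|+A_3z_P^2e$. This proves \eqref{K1}.

Now divide \eqref{K1} by $\tau$, integrate, and apply the Cauchy--Schwarz inequality. Since $\tau(1+P)\le2\e^{1/2}$ and $(1+\Lambda\F)^{1/2}\lesssim\Lambda^b$, we obtain the bound stated in the lemma.
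\end{proof}

\subsection{Summation over the levels}

\begin{proof}[Proof of Proposition \ref{main}]
Let $P_0$ be the pressure at which $z=R$, and let $P_k=2^kP_0$. Let $k_0$ be the least integer with $P_{k_0}\ge\e^{1/2}$. For small $\e$ we have $k_0\le0$. Fix $\omega\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $\omega_k(p)=\omega(p/P_k)-\omega(p/P_{k-1})$ for $p>0$, and $\omega_k=0$ for $p\le0$. With $E^\flat=E-p\zeta_R(u)$, we have for $p>0$
\begin{equation}\label{dec}
E=\omega\Big(\frac p{P_0}\Big)p\zeta_R(u)+\sum_{k=k_0}^0\omega_kE^\flat+\sum_{k\ge1}\omega_kE+\omega\Big(\frac p{P_{k_0-1}}\Big)E^\flat .
\end{equation}
Recall that $\eta_u=E_{pu}$. Every term except the last is a function $G$ as in Lemma \ref{level}. The first belongs to the second case of that lemma, with $P=P_0$. We write $z_k=z_{P_k}$.

\emph{Low levels.} For $z\lesssim R$, Taylor's formula and the evenness of $\pi$ give
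\begin{equation}\label{low}
\big|(p\partial_p)^i\partial_u^j(\eta-\zeta_R(u))\big|\lesssim z^2R^{-2-j},\qquad i\le1,\quad i+j\le2 .
\end{equation}
The same bounds hold for $E^\flat/p$. So for $k_0\le k\le0$,
\[
\Lambda\approx R,\qquad A_1\lesssim z_kR^{-3},\qquad A_2\lesssim z_k^2R^{-3},\qquad A_3\lesssim R^{-2}.
\]
The first term of \eqref{dec} obeys these bounds with $k=0$. The numbers $z_k$ form a geometric sequence with $z_0=R$, and the sets $N$ have bounded overlap. Hence the sum of these contributions is bounded by the right hand side of \eqref{mainest}.

\emph{High levels.} By \eqref{pi}, for $j\le2$ in the first bound and $j\le1$ in the second,
\begin{gather*}
|\partial_u^j\eta|\lesssim R^{-j}(R/z)^\kappa,\qquad|p\partial_p\partial_u^j\eta|\lesssim R^{-j}(z/R)^{1-\kappa},\\
\int|\eta_{uu}|\,du\lesssim R^{-1}(R/z)^\kappa .
\end{gather*}
The last bound uses $\int\zeta''=0$. The same bounds hold for $E/p$, because $z^{-\kappa}$ is integrable in $p$ near $0$. So for $k\ge1$, with $m=z_k/R$,
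\[
\Lambda\approx mR,\qquad A_1\lesssim m^{-\kappa}R^{-2},\qquad A_2\lesssim m^{-\kappa}R^{-1},\qquad A_3\lesssim m^{-1-\kappa}R^{-2}.
\]
Such a level contributes at most a constant times
\[
m^{1/2-\kappa}\Big(\frac1{R^2}+\frac\F R\Big)\|\chi\|_\infty+\e^{1/4}m^{b-\kappa}R^{b-1}\nn\chi .
\]
This is summable in $k$, since $\kappa>b\ge1/2$.

\emph{The bottom level.} Let $G$ be the last term of \eqref{dec}. It vanishes unless $p\le2\e^{1/2}$ and $|u|\lesssim R$. Here we use directly
\[
\varphi S_y=\partial_t\Phi+\partial_y\Psi-\Phi_pp_t-\Psi_uu_y-\varphi F .
\]
By \eqref{low} and $z^2\approx pv$,
\begin{gather*}
|\Phi_pp_t|+|\Psi_uu_y|\lesssim R^{-2}p|u_y|\lesssim R^{-2}(vd)^{1/2},\qquad|\varphi|\lesssim R^{-2},\\
|\Phi|\lesssim\e^{\vartheta/\gamma}R^{-2},\qquad|\Psi|\lesssim\e^{1/2}R^{-2}.
\end{gather*}
The contribution is therefore $\lesssim R^{-2}\|\chi\|_\infty+\e^cR^{1/\gamma-2}\nn\chi$.
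\end{proof}

\subsection{Higher integrability}

\begin{lemma}\label{high}
Let $M=1+|u|+z$. For every $I\Subset(0,T)$ and small $\e$,
\[
\int_I\!\int pM^r\,dy\,dt=a\int_I\!\int\rho^{\gamma+1}M^r\,dx\,dt\lesssim1 .
\]
\end{lemma}

\begin{proof}
Let $(\eta,q)$ be generated by $\zeta(\xi)=(1+\xi^2)^{r/2}$. Take $\chi=\theta(t)\PP$, with $\theta\ge0$ a cut-off equal to $1$ on $I$. We use the inequalities
\begin{equation}\label{young}
\frac{S^2}{1+p}\lesssim vS^2,\qquad\rho M^{2-2/\gamma}\lesssim p+M^2 .
\end{equation}
Together with Lemma \ref{pot}, they show that $\|\chi\|_\infty+\nn\chi\lesssim1$.

By a dyadic partition of unity, $\zeta(\xi)=\sum_{j\ge0}2^{jr}\zeta_j(2^{-j}\xi)$, where the $\zeta_j$ are supported in $[-1,1]$ and bounded in $C^4$. Since $r<1-b$, Proposition \ref{main} gives $|\iint\chi\eta_uS_y|\lesssim1$. Testing \eqref{balance} with $\chi$, we get
\[
\iint\theta(\eta p-qu)=\iint\theta\eta(S-\Pi)+\iint\theta'\eta\PP+\iint\chi\eta_u(S_y+F).
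\]
We have $|\eta_u|\le1$ and $\eta\lesssim M^r\le M^{1-1/\gamma}$. So the right hand side is bounded, by \eqref{HL}, \eqref{pL1} and \eqref{young}.

It remains to bound $\eta p-qu$ from below. Write $\xi=u+zs$ and $\xi'=u+zs'$. The generator $\xi$ gives the pair $(u,p)$. Symmetrizing, we find
\[
\eta p-qu=\frac{\vartheta\rho}2\iint\zeta(\xi)\zeta(\xi')(\xi'-\xi)\Big(\frac{\xi'}{\zeta(\xi')}-\frac\xi{\zeta(\xi)}\Big)d\pi(s)\,d\pi(s').
\]
Now $(\xi/\zeta)'\ge(1-r)/\zeta\gtrsim M^{-r}$ on the range of integration. In particular the integrand is nonnegative. If $u\ge0$, keep only $s\in(\frac14,\frac13)$ and $s'\in(\frac12,1)$. There $\zeta(\xi),\zeta(\xi')\gtrsim M^r$ and $\xi'-\xi\gtrsim z$. The case $u<0$ is symmetric. Thus $\eta p-qu\gtrsim\rho z^2M^r\approx pM^r$.
\end{proof}

\section{Limit process}\label{process}

\subsection{Limit in the continuity and momentum equations}

We prove Theorem \ref{thm1}, passing to subsequences without further mention.

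\emph{Commutation relation.} Let $\Theta(t,x)$ be Lipschitz and supported in $I\times\Omega$, and let $\chi(t,y)=\Theta(t,X^\e(t,y))$. Then $\chi_t=\Theta_t+u^\e\Theta_x$ and $\chi_y=v^\e\Theta_x$. Hence $\nn\chi\lesssim\|\nabla\Theta\|_\infty$, and \eqref{balance} becomes
\begin{equation}\label{EL}
\iint\big(\rho^\e\eta^\e\,\Theta_t+(\rho^\e u^\e\eta^\e+q^\e)\Theta_x\big)dx\,dt=-\iint\chi\,\eta^\e_u(S^\e_y+F^\e)\,dy\,dt .
\end{equation}
If $\zeta\in C_c^\infty(\mathbb R)$, Proposition \ref{main} bounds this by $C_\zeta(\|\Theta\|_\infty+\e^c\|\nabla\Theta\|_\infty)$. By the Hahn--Banach theorem, the entropy dissipation is the sum of a bounded sequence of measures and a sequence tending to zero in $(W_0^{1,\infty})^*$. It is therefore precompact in that space.

On the support of such a pair we have $|u|\lesssim1+z$ and, by \eqref{pi},
\begin{equation}\label{growth}
|\eta|\lesssim(1+z)^{-\kappa},\qquad|q|\lesssim\rho z(1+z)^{-\kappa}.
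\end{equation}
So both components of the Eulerian pair are $\lesssim\rho(1+z)^{1/2}$. By \eqref{pL1} they are bounded in $L^s$ for some $s>2$.

Let $\mathfrak n_{t,x}$ be the Young measure of $(\rho^\e,u^\e)$ on $\mathbb H$. By the energy bound, mass can be lost only towards $\rho=0$. The weak limits of the pairs and of their products are thus represented by $\mathfrak n_{t,x}$. Apply Proposition \ref{divcurl} to a countable dense set of generators. We find that \eqref{tartar} holds for a.e. $(t,x)$ and all $\zeta_1,\zeta_2\in C_c^\infty$. By Lemma \ref{high}, at a.e. point
\begin{equation}\label{mom}
\overline{\rho u^2+\rho^\gamma+\rho^{\gamma+1}M^r}<\infty .
\end{equation}

\emph{The third moment.} Fix such a point, with $\mathfrak n\ne0$, and choose $\zeta_1\ge0$ with $\overline{\rho\eta_1}>0$. By \eqref{mom} and dominated convergence, \eqref{tartar} extends to bounded continuous $\zeta_2$. Let $\zeta_2$ be $\xi|\xi|$ truncated at $\pm L$. It is odd and nondecreasing, so $\rho u\eta_2+q_2\ge0$. Uniformly in $L$, \eqref{growth} gives
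\[
|\rho\eta_2|\lesssim\rho u^2+\rho^\gamma,\qquad\rho|\eta_1q_2-\eta_2q_1|\lesssim\rho+\rho^{\gamma+1}z^{1-\kappa}.
\]
Since $1-\kappa<r$, it follows from \eqref{tartar} and \eqref{mom} that $\overline{\rho u\eta_2+q_2}$ is bounded uniformly in $L$. The Eulerian flux generated by $\xi|\xi|$ is bounded below by a multiple of $\rho|u|^3$; see \cite[Section 2]{CP}. Fatou's lemma gives $\overline{\rho|u|^3}<\infty$.

\emph{Strong convergence.} By Proposition \ref{reduction}, $\mathfrak n_{t,x}$ is zero or a unit point mass. Hence $\rho^\e\to\rho$ a.e., and $u^\e\to u$ a.e. on $\{\rho>0\}$. The energy bound and Lemma \ref{high} then give the strong convergences in (i).

The sequences $\rho^\e$ and $\rho^\e u^\e$ are bounded in $L^\infty(0,T;L^{2\gamma/(\gamma+1)})$. By \eqref{G}, their time derivatives are bounded in $L^2(0,T;(W_0^{1,\infty})^*)$. They therefore converge weakly, uniformly in $t$, and the continuity equation passes to the limit. This proves (i), and also shows that $Y^\e\to Y$ uniformly. Letting $\e\to0$ in the bound for \eqref{EL} proves (ii).

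\emph{The momentum equation.} Under \eqref{EI} we have $\F\to0$. Use in \eqref{EL} the generator $\xi\,\omega(2\xi/R)$, which is $R$ times a generator of the form $\zeta_R$. Proposition \ref{main} gives
\[
\limsup_{\e\to0}\Big|\iint\chi\,\eta_u^\e S_y^\e\Big|\lesssim\frac{\|\Theta\|_\infty}R .
\]
The function $\eta_u^\e-1$ is bounded, and it vanishes unless $|u^\e|+z^\e>R/2$. That set has $dy\,dt$-measure $\lesssim R^{-2}$. So \eqref{EI} implies
\[
\lim_{R\to\infty}\limsup_{\e\to0}\iint|\eta_u^\e-1|\,|F^\e|\,dy\,dt=0 .
\]
Finally, $\iint\chi F^\e\,dy\,dt=\iint\Pi^\e\Theta_x\,dx\,dt$. Let $\e\to0$ in \eqref{EL}, and then let $R\to\infty$. The pair $(\rho\eta,\rho u\eta+q)$ converges to $(\rho u,\rho u^2+p)$ and is dominated by a multiple of $\rho(1+u^2+z^2)$. This proves (iii) and completes the proof of Theorem \ref{thm1}. \qed

In the setting of Corollary \ref{cor}, the energy identity gives \eqref{H}, and \eqref{EI} is trivial. The initial data are attained by (i), and the energy inequality follows from Fatou's lemma. This proves the corollary. \qed

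\subsection{Limit for the wave function, magnetic field and transverse velocity}

We prove Theorem \ref{thm2}. By Section \ref{viscous}, Theorem \ref{thm1} applies with \eqref{SPi}. In particular $Y^\e\to Y$ uniformly. By \eqref{pL1}, we also have $\rho^\e\to\rho$ in $L^2(Q)$.

\emph{The wave function.} Since $\int v^\e dy=1$, the sequence $\psi^\e$ is bounded in $L^\infty(0,T;H_0^1)\cap W^{1,\infty}(0,T;H^{-1})$. It therefore converges uniformly. Moreover,
\[
\int v^\e\psi^\e\chi\,dy=\int_\Omega(\psi^\e\chi)(t,Y^\e)\,dx\longrightarrow\int\psi\chi\,dV(t).
\]
So the Schr\"odinger equation holds in the limit.

\emph{The magnetic field.} By \eqref{energy}, $\h^\e\rightharpoonup\h$ in $L^2(0,T;H_0^1)$. To obtain strong convergence, divide $(0,1)$ into $n$ equal intervals $\Delta_i$. Choose $0\le\chi_i\in C_c^\infty(\Delta_i)$ with integral one, and set
\[
\h_i^\e(t)=\frac{\int_\Omega\h^\e\chi_i(Y^\e)\,dx}{\int_\Omega\chi_i(Y^\e)\,dx}.
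\]
The denominator converges uniformly. It equals $\int v^\e\chi_i\,dy$, and is bounded away from zero by Jensen's inequality and the bound on $\int(v^\e)^{1-\gamma}dy$.

The numerator is bounded. By \eqref{Lwh}, its derivative is at most $C_n(1+\|\rho^\e\|_2\|\h_x^\e\|_2)$. This is bounded in $L^s(0,T)$ for some $s>1$, by \eqref{pL1}. Hence $\h^\e_i$ is precompact in $C([0,T])$. The measure $\rho\,dx$ does not charge the level sets of $Y(t,\cdot)$. It follows that $\sqrt{\rho^\e}\sum_i\h_i^\e\one_{\Delta_i}(Y^\e)$ is precompact in $L^2(Q)$.

Each set $\{Y^\e(t,\cdot)\in\Delta_i\}$ is an interval of mass $1/n$, and the lengths of these intervals add up to one. Therefore
\[
\int_\Omega\rho^\e\Big|\h^\e-\sum_i\h_i^\e\one_{\Delta_i}(Y^\e)\Big|^2dx\le\frac1n\|\h_x^\e\|_2^2 .
\]
As $n$ is arbitrary, $\sqrt{\rho^\e}\,\h^\e$ is precompact in $L^2(Q)$. Its limit is $\sqrt\rho\,\h$.

\emph{The transverse velocity.} The sequence $\sqrt{\rho^\e}\,\w^\e$ has a weak limit $\mathbf W$ in $L^2(Q)$. If $\mu_0=0$, define $\w=\mathbf W/\sqrt\rho$ on $\{\rho>0\}$. If $\mu_0>0$, let $\w$ be the weak limit of $\w^\e$ in $L^2(0,T;H_0^1)$, so that $\mathbf W=\sqrt\rho\,\w$. In both cases $\rho^\e\w^\e\rightharpoonup\rho\w$ in $L^1(Q)$ and $\mu_\e\w_x^\e\rightharpoonup\mu_0\w_x$ in $L^2(Q)$.

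\emph{The equations.} The viscous solutions satisfy \eqref{W1}--\eqref{W3} with $\mu_\e$ in place of $\mu_0$ and $p-S^\e$ in place of $p$. Their initial values converge weakly in $L^{2\gamma/(\gamma+1)}$. The convergences above give \eqref{W2} and \eqref{W3} directly.

Next, $\rho^\e S^\e\to0$ and $\rho^\e\Pi^\e\to\rho\Pi$ in $L^1(Q)$, while $\rho^\e p^\e\to\rho p$ in $L^1(I\times\Omega)$. So \eqref{W1} holds for $\chi$ vanishing near $t=0$. The general case follows by a cut-off in time, because $\rho p\in L^1(Q)$ and $\rho u$ is weakly continuous with initial value $\rho_0u_0$.

The right hand side of \eqref{energy} tends to zero in $L^1(0,T)$. Integrate \eqref{energy} from $0$ to $t$, and then against a nonnegative function of $t$. Lower semicontinuity gives \eqref{enineq}.

\emph{The Eulerian momentum equation.} The force $\alpha(|\psi^\e|^2)_y$ is bounded in $L^2(dy\,dt)$, so it satisfies \eqref{EI}. If $\h^\e\equiv0$, Theorem \ref{thm1}(iii) finishes the proof.

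Suppose instead that $\rho>0$ a.e. The Lorentz force $f^\e=\beta\h^\e\cdot\h_x^\e$ is bounded in $L^{4/3}(Q)$, and
\[
\limsup_{\e\to0}\big|\{|f^\e|>L\rho^\e\}\big|\le\big|\{\rho\le L^{-1/2}\}\big|+CL^{-1/2}.
\]
The right hand side tends to zero as $L\to\infty$, so \eqref{EI} holds again. Moreover $\h^\e\to\h$ in measure, and $\h^\e$ is bounded in $L^4(Q)$. Hence $\Pi^*=\Pi$, and Theorem \ref{thm1}(iii) completes the proof of Theorem \ref{thm2}. \qed

\end{document}
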